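\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\ac{\operatorname{ac}}
\def\cro{\operatorname{cr}}

\begin{document}

\title{Illumination and Packing of Knotted Flux Tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that only finitely many knot types can be tied in a magnetic flux
tube of given volume, flux and energy, and that only finitely many have
asymptotic crossing number below a given bound. If $B$ is a divergence-free
field of unit flux in a tube of knot type $K$, and $t(K)$ is the number of
tetrahedra needed to triangulate the exterior of $K$, then
$$t(K)\leq c\left(1+\iint\frac{|B(x)|\,|B(y)|}{|x-y|^2}\,dx\,dy\right)^{6}.$$
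The asymptotic crossing number can be used in place of the integral. No
assumption is made on the field lines.

The proof rests on lemmas about packing and turning. A bound on the integral
lets us cut space into boundedly many columns, each entered by little flux.
The tube may be packed into these columns in any number of sheets, but the
complexity of its exterior depends only on how often the sheets turn back.
A rounding argument then limits the turning.
\end{abstract}

\maketitle

\section{Introduction}

A magnetic field trapped in a knotted tube cannot relax to zero energy.
Freedman and He \cite{FH} proved that, for fixed volume and flux, the energy
is at least proportional to $2g-1$, where $g$ is the genus of the knot.
Moffatt \cite{Mo} proposed the least energy as a measure of the complexity
of a knot. Does it measure complexity even in the weak sense that only
finitely many knot types lie below each energy level?

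For energies of a single curve, such as ropelength or M\"obius energy,
the answer is yes, because they control the crossing number
\cite{BS,FHW}. That argument is not available for a tube. The crossings we
can count are crossings of field lines, and these lines need not close up or
resemble the core of the tube. The genus does not settle the matter either.

\begin{example}[Knots with bounded genus]\label{twist}
The twist knots have genus one and unbounded crossing number. If we thicken
the usual picture of such a knot and let the field run parallel to the core,
each extra twist costs more energy. But we could instead spread the tube into
many thin interleaved sheets, and let a typical field line run around it
thousands of times before it nearly closes. The genus bound leaves open
whether such designs could keep the energy bounded on the whole family.
\end{example}

We show that no design can do this, for any infinite family of knots.

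\begin{defn}
A \emph{flux tube} of type $K$ is a smooth solid torus $V\subset\R^3$ whose
core has knot type $K$, with a smooth divergence-free field $B$ on $V$,
tangent to $\partial V$, whose flux $\Phi$ through a meridian disk is not
zero. Borrowing a term of Buck and Simon \cite{BS}, we call
$\int_V|B(y)|\,|x-y|^{-2}dy$ the \emph{illumination} of the point $x$. The
\emph{total illumination} of the tube is the scale-invariant number
$$I(B)=\frac1{\Phi^2}\int_V\int_V\frac{|B(x)|\,|B(y)|}{|x-y|^2}\,dx\,dy\;.$$
\end{defn}

\begin{defn}
The \emph{asymptotic crossing number} of $K$ is
$$\ac(K)=\inf\;\cro(L)/d^2\;,$$
where $\cro$ is crossing number, and $L$ ranges over all knots that have
winding number $d\geq1$ in a solid torus of type $K$. This is the version in
\cite[Problem 1.68]{Ki}; in \cite{FH} it is called the quadratic asymptotic
crossing number. We write $t(K)$ for the least number of tetrahedra that can
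be glued along faces to form the exterior of $K$.
\end{defn}

Throughout, $K$ is a nontrivial knot type, and $c$ denotes a positive
absolute constant that may change from one use to the next.

\begin{theorem}\label{main}
Every flux tube of type $K$ satisfies
$$t(K)\leq c\,(1+I(B))^6\;.$$
Likewise,
$$t(K)\leq c\,(1+\ac(K))^6\;.$$
\end{theorem}

At most $\exp(ct\log t)$ manifolds can be built from $t\geq2$ or fewer
tetrahedra, and the exterior determines a knot up to reflection \cite{GL}.
So we have the following.

\begin{cor}\label{finite}
For $M\geq2$, at most $\exp(cM^6\log M)$ knot types have $\ac(K)\leq M$ or
admit a flux tube with $I(B)\leq M$.
\end{cor}

The statement about magnetic energy follows from this, in Section
\ref{energy}.

Finiteness would be a consequence of the conjecture of Freedman and He that
$\ac(K)=\cro(K)$, and we do not address that equality. They proved
$\ac(K)\geq2g-1$. For hyperbolic knots, He \cite{He} gave a lower bound in
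terms of the maximal cusp, which also stays bounded in Example \ref{twist}.
Ito \cite{Ito} proved a bound that gives finiteness among knots of bounded
braid index, and Stoimenow \cite{St} treated cables of adequate knots. For
arbitrary satellites, Lackenby \cite{La} proved $\cro(L)\geq\cro(K)/10^{13}$,
with no factor $d^2$, and suggested that his methods might bear on $\ac(K)$.
Ketchell \cite{Ke} has recently given bounds on the crossing number and arc
index of a satellite that take the wrapping number into account. Bounds for
magnetic energy by crossing number are stated in \cite{MR}; as we understand
them, they depend on identifying asymptotic with ordinary crossing number. We
know of no earlier lower bound for $I(B)$ or $\ac(K)$ that tends to infinity
along every sequence of distinct knots.

Our proof has parallels with the method of Buck and Simon \cite{BS}. They compare
illumination with the length packed near a point at each scale, and they
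control the packing by turning, since an arc that goes out and comes back
must turn. Both steps have analogues here. A comparison in the opposite direction
bounds the number of places where flux is densely packed (Lemma
\ref{packing}). A count of turns is applied to the curves in which the
boundary of the tube meets vertical walls (Lemma \ref{oscillation}). The main
new ingredient is Lemma \ref{splitting}, which uses that count to divide
a cycle into two cycles of smaller winding number at no extra cost. Borrowed
ideas are credited where they occur.

\section{Lemmas on packing and turning}

We work with piecewise linear objects, and regard $S^3$ as
$S^2\times[-1,1]$ with two balls attached. A \emph{grid} is a finite connected
graph in $S^2$, without loops, in which each face is bounded by a simple
closed curve. The products of $[-1,1]$ with the vertices, edges and closed
faces are the \emph{posts}, \emph{walls} and \emph{columns}. Each column is a
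ball.

Let $V$ be a solid torus of type $K$, let $T=\partial V$, and let $X$ be the
closure of $S^3-V$. We always assume that $T$ lies in $S^2\times(-1,1)$ and is
transverse to the posts and walls. Each attached ball may lie in $V$ or in
$X$. Write $V^\circ$ and $X^\circ$ for the parts of $V$ and $X$ in
$S^2\times[-1,1]$. We call $V$ \emph{local} if, for each column $C$, every
loop in $T\cap C$ is null-homotopic in $T$.

A \emph{cycle} is an integer $1$-cycle $z$ in the interior of $V^\circ$,
missing the posts and transverse to the walls. Its \emph{degree} is its class
in $H_1(V)=\Z$. Its \emph{weight} $|z|_w$ on a wall $w$ is the number of
intersection points, counted with the absolute values of their
multiplicities. For a column $C$, let $|z|_C$ be the sum of the weights on the
walls of $C$. We say that $z$ \emph{guards} $C$ if $\deg z>0$ and
$|z|_C\leq\deg z$.

Guarding has the following effect. Let $\alpha$ be a circle of
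$T\cap\partial C$, homologous to $a$ meridians plus $b$ preferred longitudes.
Its linking number with $z$ is $a\deg z$, and it bounds two disks in the
sphere $\partial C$. So $2|a|\deg z\leq|z|_C$, and $a=0$. A longitude is
knotted and cannot lie on a sphere, so $\alpha$ bounds a disk in $T$. Each
component of $T\cap C$ therefore lies in a disk or is the complement of
disjoint disks. Hence
\begin{equation}\label{rank}
C\text{ guarded}\ \Longrightarrow\
H_1(T\cap C)\to H_1(T)\text{ has rank $0$ or $2$}.
\end{equation}
This dichotomy, and the choice of a smallest box in the next proof, are
modeled on Pardon \cite{Pa}.

A square through which much flux passes makes a definite contribution to the
illumination, so there cannot be many such squares. Our first lemma turns
this into a grid. The counting is of the kind used for adaptive dyadic
partitions \cite{BiS} and for separators of circle packings \cite{MTTV}.

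\begin{lemma}[Packing and illumination]\label{packing}
Let $M=I(B)$ for a flux tube of type $K$, or let $M=\cro(L)/d^2$ for a knot
$L$ of winding number $d\geq1$ in a solid torus of type $K$. For
$0<\epsilon\leq1$ there are a grid with at most $c(1+M/\epsilon^2)$ columns, a
local solid torus of type $K$, and a cycle $z$ of positive degree, such that
$|z|_C\leq\epsilon\deg z$ for every column $C$.
\end{lemma}

\begin{proof}
Put $\delta=\epsilon/2$. In each case we shall place $V$ in $\R^2\times\R$
and give each square $Q\subset\R^2$ a \emph{load}. Call $Q$ \emph{heavy} if its
load exceeds $\delta$, and \emph{light} otherwise. Tile the plane by squares
of large side $S$, translated by a uniformly random vector in $[0,S]^2$, and
consider all their dyadic subsquares. We first show that
\begin{equation}\label{heavy}
\text{the expected number of heavy squares is at most }cM/\delta^2.
\end{equation}

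\smallskip\noindent\emph{Flux tubes.}
Normalize so that $\Phi=1$, and extend $B$ by zero. For a unit vector
$\theta$, let $\rho_\theta$ be the function on $\theta^\perp$ obtained by
integrating $|B|$ along lines parallel to $\theta$. In polar coordinates about
$x$, the illumination of $x$ is
$\frac12\int_{S^2}\int_\R|B(x+u\theta)|\,du\,d\theta$. Thus
$$\int_{S^2}\int_{\theta^\perp}\rho_\theta^2\;d\theta=2I(B)\;,$$
and we may choose the vertical direction so that $\rho=\rho_\theta$ has
$\int\rho^2\leq M$. Since $B$ is tangent to $\partial V$, its extension is
weakly divergence-free. Mollifying it preserves the flux and does not increase
$\int\rho^2$. So we may assume that $B$ is smooth and supported in the
interior of a slightly larger, piecewise linear, solid torus $V$ of type $K$.

The load of $Q$ is $\int_{\partial Q}\rho$. If $Q$ has side $\ell$, the
points where $\rho\leq\delta/(8\ell)$ contribute at most $\delta/2$ to it. So
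a heavy square gets more than $\delta/2$ from the remaining points. For any
$\psi\geq0$, the expected sum of $\int_{\partial Q}\psi$ over the squares of
side $\ell$ is $(4/\ell)\int\psi$. The expected number of heavy squares is
therefore at most
$$\sum_\ell\frac8{\delta\ell}\int_{\{\rho>\delta/(8\ell)\}}\rho
\;=\;\frac8\delta\int\rho\sum_{\ell>\delta/(8\rho)}\frac1\ell
\;\leq\;\frac{128}{\delta^2}\int\rho^2\;.$$

\smallskip\noindent\emph{Satellites.}
Take a minimal diagram of $L$. Replacing it by $j$ parallel copies multiplies
the number of crossings by $j^2$ and the degree by $j$. So we may assume that
$L$ is a link of degree $d$, with $\delta d\geq200$, having a connected
diagram with $N=Md^2$ crossings. Subdivide each edge of the diagram twice, to
get a simple plane graph with $5N$ vertices, and extend this to a
triangulation of the sphere. By the circle packing theorem \cite{Ste}, we can
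redraw the graph so that its vertices are centers of disks with disjoint
interiors, and its edges are segments joining centers of tangent disks.
Isotope $L$, carrying $V$ along, so that it projects to this drawing. The
drawing is covered by $5N$ disks, and in each it consists of at most four
radii.

The load of $Q$ is $1/d$ times the number of points of $L$ over
$\partial Q$. Almost surely each disk accounts for at most $8$ of them, so the
boundary of a heavy square meets more than $\delta d/8$ disks. Let $Q$ have
side $\ell$, and put $r=200\ell/(\delta d)\leq\ell$. A disk of radius at least
$r$ that meets $\partial Q$ contains a disk of radius $r$ lying within $2r$ of
$\partial Q$. Comparing areas, there are at most
$6\ell/r+4\leq\delta d/16$ such disks. So the boundary of a heavy square meets
more than $\delta d/16$ disks of radius less than $r$. A disk $D$ of radius
$r_D\leq\ell$ meets the boundaries of at most $12r_D/\ell$ squares of side
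$\ell$, on average. The expected number of heavy squares is therefore at most
$$\frac{16}{\delta d}\sum_D\ \sum_{\ell>\delta d\,r_D/200}\frac{12r_D}\ell
\;\leq\;\frac{cN}{\delta^2d^2}\;.$$
This proves (\ref{heavy}).

\smallskip\noindent\emph{The grid.}
If $S$ is large, we can fix a translation for which there are at most
$cM/\delta^2$ heavy squares, everything is in general position, and the
projection of $V$ lies inside one square of side $S$. Call $Q$
\emph{essential} if $T\cap(Q\times\R)$ contains a loop that is essential in
$T$. The square containing the projection is light and essential. A vertical
line meets $T$ in finitely many points and intervals, so by compactness no
sufficiently small square is essential. Let $Q_0$ be a light essential square
of least size.

Divide $Q_0$ into four, and keep dividing heavy squares until all the pieces
are light. There are at most $4+cM/\delta^2$ pieces, and none is essential.
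They and the outside of $Q_0$ are the faces of a grid in
$S^2=\R^2\cup\{\infty\}$. Identify the vertical factor $\R$ with $(-1,1)$.

For a satellite, take $z=L$. For a flux tube, triangulate $V$ so that the
posts and walls meet it in subcomplexes. The fluxes of $B$ through the
triangles define a real cycle of degree $1$ in the dual $1$-skeleton, with
weight at most $\delta$ on each column. Approximate it by a rational cycle
and clear denominators to get $z$.

In both cases $|z|_C\leq\epsilon\deg z$, so every column is guarded. The part
of $T$ over $Q_0$ contains an essential loop, so it contains the complement of
disjoint disks in $T$. The part in the outer column lies in those disks. Thus
$V$ is local.
\end{proof}

Suppose that $T$ meets each wall in arcs only. These arcs cut the walls into
disks, which we call \emph{regions}, and their endpoints cut the posts into
\emph{segments}. Each region or segment lies in $V$ or in $X$. Let $s(R)$ be
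the number of segments in the boundary of a region $R$. A region with
$s(R)=1$ is cut off by an arc that leaves a post and turns back to it. Such a
region is a \emph{fold} if it lies in $V$.

We call $V$ \emph{tidy} if $T$ meets each wall in arcs, meets each column in
disks, and every region in $X$ has $s(R)\geq2$. A tidy solid torus is local.
The next lemma is a form of the usual normalization of a surface, in which
cycles keep the torus from collapsing.

\begin{lemma}[Tidying and guards]\label{tidying}
Suppose $V$ is local and each column is guarded by one of the cycles
$z_1,\dots,z_r$. Then we can replace $V$ by a tidy solid torus of the same
type, and the $z_i$ by cycles of the same degrees and of no larger weight on
any wall, so that each fold has nonzero algebraic intersection with some
$z_i$.
\end{lemma}

\begin{proof}
Consider all local solid tori of type $K$ with cycles of the given degrees and
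no larger weights. Choose one that minimizes the number of points of $T$ on
posts and then the number of circles of $T$ in walls. Every column is still
guarded.

We use the following surgery. Let $D$ be a disk in the interior of a column,
with $D\cap T=\partial D$, where $\partial D$ bounds a disk $D'\subset T$.
Since $V$ and $X$ are irreducible, $D\cup D'$ bounds a ball in one of them. So
$(T-D')\cup D$ bounds a solid torus of type $K$, and this is again local. If
the ball lies in $X$, keep the cycles. If it lies in $V$, each $z_i$ has
algebraic intersection zero with $D$. Discard the part of $z_i$ in the ball,
and close up the rest by arcs parallel to $D$. Degrees are unchanged and no
weight increases.

If $T$ meets a wall in a circle, take an innermost one. It bounds a disk
$D'\subset T$, since $V$ is local. Push the disk that it bounds in the wall
slightly to the side away from $D'$, and do the surgery. This removes the
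circle, contrary to minimality.

If $T\cap C$ has a component other than a disk, the loop theorem gives a
compressing disk $D$ for $T\cap C$ in the ball $C$. Again $\partial D$ bounds
a disk $D'\subset T$. This disk is not contained in $C$, so it contains a
circle of $T\cap\partial C$, which meets a post. The surgery contradicts
minimality.

Finally, let $R$ be a region with $s(R)=1$ that either lies in $X$ or has
algebraic intersection zero with every $z_i$. In the second case, cut each
$z_i$ at $R$ and close it up on both sides, so that it misses $R$. Now isotope
$T$ across $R$ and past the post. This removes two points on the post and
keeps the cycles inside $V$. In each column, $T\cap C$ is either unchanged up
to isotopy or gains one band. So the rank of $H_1(T\cap C)\to H_1(T)$ is at
most $1$, and by (\ref{rank}) it is $0$. The new torus is local, contrary to
minimality.
\end{proof}

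An arc that returns to its own post has to turn. In a tidy position, the
folds are the innermost turns, and they pay for all the branching in their
wall, however many sheets are packed there.

\begin{lemma}[Oscillation and folds]\label{oscillation}
Let $V$ be tidy, and let $w$ be a wall containing $F_w$ folds. Summing over
regions of $w$,
$$\sum_{R\subset V}(s(R)-2)\leq0
\qquad\text{and}\qquad
\sum_{R\subset X}(s(R)-2)\leq F_w\;.$$
\end{lemma}

\begin{proof}
If $T\cap w$ has $a$ arcs, then $w$ has $a+1$ regions and $2a+2$ segments. So
the two sums add up to zero. The only negative terms are those of the folds,
each equal to $-1$.
\end{proof}

We come to the central lemma.

\begin{lemma}[Splitting and folds]\label{splitting}
Let $V$ be tidy, let $z$ be a cycle of degree $p$, and let $k$ be prime to
$p$, with $0<k<p$. Let $u_w$ be the number of folds in the wall $w$ that have
algebraic intersection zero with $z$. Then $V$ contains cycles $z'$ and $z''$,
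of degrees $k-1$ and $p-k-1$, such that for every wall
$$|z'|_w+|z''|_w\leq|z|_w+u_w\;.$$
\end{lemma}

Two special cases may help to explain the statement. They are not used in the
proof.

\subsection{Special cases of Lemma \ref{splitting}}

\subsubsection{$z$ is a bundle of parallel strands}
If $z=pz_0$ with $\deg z_0=1$, take $z'=(k-1)z_0$ and $z''=(p-k-1)z_0$. Here
the loss of two units of degree is unnecessary.

\subsubsection{$z$ is a cable}
Let $z$ be a connected $p$-strand cable, and let $V$ be a thin neighborhood of
the $p$ fins that join it to its core. No proper part of $z$ is a cycle, so
the new cycles must go where $z$ does not, for instance along the core, where
the fins branch. There is room for them because they can give up one strand of
$z$ in each fold that $z$ crosses. By Lemma \ref{oscillation}, the folds
account for all the branching in the same wall.

\subsection{Proof of Lemma \ref{splitting}}

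We record $z$ by integer labels on the segments, rescale the labels, and round
down. The rounding errors are those of the Euler cocycle of a group of
rotations of the circle (see \cite{Gh}).

\subsubsection{Label the segments}
The walls cut $V^\circ$ into balls. Form the graph with a vertex for each ball
and an edge for each region in $V$, and co-orient each wall. A cycle $y$
determines a cycle in this graph, whose coefficient $y(R)$ is the algebraic
intersection of $y$ with $R$. We have $\sum_{R\subset w}|y(R)|\leq|y|_w$, and
every integer cycle in the graph comes from a cycle in $V$ for which equality
holds on all walls. So we may work in the graph.

A small circle around a segment $e\subset V$ gives a cycle $m_e$, with
coefficient $\pm1$ on the regions adjacent to $e$ and $0$ elsewhere. The
manifold $V^\circ$ is obtained from a neighborhood of the graph by attaching
$2$-handles along these circles. Hence the $m_e$ generate the cycles of degree
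zero, and we can write
$$z=pz_0+\sum_ef(e)\,m_e\;,\qquad\deg z_0=1\;.$$
By adding multiples of the $m_e$ to $z_0$, we arrange that $0\leq f(e)<p$. Put
$\lambda=k/p$, and define
\begin{align*}
z'&=(k-1)z_0+\sum_e\lfloor\lambda f(e)\rfloor\,m_e\;,\\
z''&=(p-k-1)z_0+\sum_e\lfloor(1-\lambda)f(e)\rfloor\,m_e\;.
\end{align*}
These have the required degrees.

\subsubsection{Compute in one region}
Fix a region $R\subset V$, and put $\phi=z(R)$. Let $e_1,\dots,e_r$ be those
segments of $R$ whose labels are not zero, so $r\leq s(R)$. Put $a_i=f(e_i)$
if $m_{e_i}(R)=1$, and $a_i=p-f(e_i)$ if $m_{e_i}(R)=-1$. Let $j$ be the number
of indices of the second kind, minus $z_0(R)$. Then $1\leq a_i\leq p-1$ and
$$\phi=\sum_ia_i-jp\;.$$
Since $k$ is prime to $p$, no $\lambda a_i$ is an integer. In particular
$\lfloor\lambda a_i\rfloor+\lfloor\lambda(p-a_i)\rfloor=k-1$, and so
$z'(R)=\sum_i\lfloor\lambda a_i\rfloor-j(k-1)$. The same holds for $z''$ with
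$p-k$ in place of $k$. If $\xi$ is the sum of the fractional parts of the
$\lambda a_i$, we get
$$z'(R)=\lambda\phi+j-\xi\;,\qquad z''(R)=(1-\lambda)\phi+j-(r-\xi)\;.$$

\subsubsection{Bound the new coefficients}
We claim that, unless $r=\phi=0$,
\begin{equation}\label{oneregion}
|z'(R)|+|z''(R)|\leq|\phi|+r-2\;.
\end{equation}
If $r=0$, then $\phi=-jp$ with $j\neq0$, and the left side is
$|j|(p-2)\leq|\phi|-2$. Suppose $r\geq1$. The left side is the larger of
$|\sigma|$ and $|\Delta|$, where
\begin{align*}
\sigma&=z'(R)+z''(R)=\phi+2j-r\;,\\
\Delta&=z'(R)-z''(R)=(2\lambda-1)\phi+r-2\xi\;.
\end{align*}
Since $0<\xi<r$, we have $|\Delta|<|\phi|+r$. But $\Delta$ is an integer with
the parity of $\sigma$, which is the parity of $|\phi|+r$. So
$|\Delta|\leq|\phi|+r-2$. For $\sigma$ there are three cases.
\begin{itemize}
\item If $1\leq j\leq r-1$, then $|2j-r|\leq r-2$.
\item If $j\leq0$, then $\phi\geq r-2j$, so $0\leq\sigma\leq|\phi|-r$.
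\item If $j\geq r$, then $\phi\leq-r-(j-r)p\leq r-2j$, so
$0\leq-\sigma\leq|\phi|-r$.
\end{itemize}
In each case $|\sigma|\leq|\phi|+r-2$, and (\ref{oneregion}) follows.

\subsubsection{Sum over a wall}
If $r=\phi=0$, then $z'(R)=z''(R)=0$. Thus
$$|z'(R)|+|z''(R)|\leq|z(R)|+s(R)-2$$
for every region in $V$, except that for a fold with $z(R)=0$ we must add $1$
to the right side. Sum over the regions of $w$ that lie in $V$, and apply the
first inequality of Lemma \ref{oscillation}. \qed

\section{Proof of Theorem \ref{main}}

The theorem follows from Lemma \ref{packing} and two estimates, which we prove
in the next two subsections.

\begin{prop}\label{fewfolds}
Suppose $V$ is local for a grid with $n$ columns, and $z$ is a cycle of
positive degree with $|z|_C\leq\epsilon\deg z$ for every $C$. If
$\epsilon^3n\leq10^{-7}$, then some tidy solid torus of type $K$ has at most
$c(1+\epsilon n)^3$ folds.
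\end{prop}

\begin{prop}\label{fewtets}
If a tidy solid torus of type $K$ has $F$ folds, then $t(K)\leq cF$.
\end{prop}

Let $M$ be as in Lemma \ref{packing}, and apply that lemma with
$\epsilon=\epsilon_0/(1+M)$, where $\epsilon_0$ is a small absolute constant.
Then
$$\epsilon^3n\leq c(\epsilon^3+M\epsilon)\leq2c\epsilon_0\;,$$
so we can fix $\epsilon_0$ to make $\epsilon^3n\leq10^{-7}$. With this choice,
$\epsilon n\leq c(1+M)^2$. The two propositions give $t(K)\leq c(1+M)^6$. For
the second inequality of the theorem, take the infimum over $L$. \qed

\subsection{Bounding the number of folds}

Lemma \ref{tidying} bounds the number of folds by the total weight of a family
of guards. The cycle $z$ guards every column, but its degree and weight may be
enormous. We shall peel off a cycle of small degree that guards most columns.
We then peel off a second cycle for most of the remaining columns, and a third
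for the rest. The difficulty is that the earlier cycles have to be kept inside
the torus while the later ones are found.

\subsubsection{Peel off one cycle}\label{peel}
Let $V$ be local, let $z$ be a cycle of positive degree, and let $Y$ be a
finite family of other cycles, with total weights $b_w$ on walls and $b_C$ on
columns. Let $k\geq3$ be a power of $3$, and suppose that
$$v_C:=\frac{|z|_C}{\deg z}+\frac{b_C}k\leq\frac12\qquad\text{for every }C.$$
Let $H$ be any set of columns. We claim there is a local solid torus of type
$K$ that contains cycles with the degrees of those in $Y$ and no larger
weights, and also cycles $z^*$ and $\gamma$ of positive degree, such that
\begin{enumerate}
\item[(a)] $|z^*|_C\leq2v_C\deg z^*$ for every $C$;
\item[(b)] $\sum_C|\gamma|_C\leq12k\sum_Cv_C$;
\item[(c)] $\gamma$ guards all but at most $18\sum_{C\in H}v_C$ of the columns
in $H$.
\end{enumerate}

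Replacing $z$ by a multiple, we may assume that its degree is $p=4km$ for an
integer $m$. Starting from $z_0=z$, perform the following step for
$i=1,\dots,m$.

Apply Lemma \ref{tidying} to $z_{i-1}$ together with $Y$. If $3$ divides
$\deg z_{i-1}$, apply Lemma \ref{splitting} with $1$ in place of $k$, replace
$z_{i-1}$ by the resulting $z''$, and tidy again. The degree is now prime to
$k$. Apply Lemma \ref{splitting} with $k$, and call the two cycles
$\gamma_i=z'$ and $z_i=z''$. Let $V_i$ be the current solid torus. It contains
$\gamma_i$, $z_i$ and the current family $Y$. We do not carry $\gamma_i$ into
the next step.

After each tidying, a fold that has algebraic intersection zero with the
current $z$ must meet a member of $Y$. So $u_w\leq b_w$ in each of the at most
two splittings of a step, and
\begin{equation}\label{step}
|\gamma_i|_C+|z_i|_C\leq|z_{i-1}|_C+2b_C\;.
\end{equation}
A step lowers the degree by at most $k+3\leq2k$. At all stages, therefore, the
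current $z$ has degree at least $p/2>k$, and its weight on $C$ is at most
$$|z|_C+2mb_C\leq pv_C\leq p/2\;.$$
So it guards every column, and each use of the two lemmas is justified. This
also proves (a) for $z^*=z_i$, whatever $i$ we choose.

Summing (\ref{step}) gives $\sum_i|\gamma_i|_C\leq pv_C$. The average of
$|\gamma_i|_C$ over $i$ is thus at most $4kv_C$. If $\gamma_i$ does not guard
$C$, then $|\gamma_i|_C>k-1\geq2k/3$. So the average number of columns in $H$
not guarded by $\gamma_i$ is at most $6\sum_{C\in H}v_C$. For some $i$, both
this number and $\sum_C|\gamma_i|_C$ are at most three times their averages.
Take $V_i$, $z^*=z_i$ and $\gamma=\gamma_i$. This proves the claim.

\subsubsection{Peel three times}
Put $\eta=1/200$. Begin with $Y$ empty, and let $H_0$ be the set of all
columns. In round $j=1,2,3$, let $W_{j-1}=\sum_Cb_C$ be the total weight of
the current family $Y$, and let $k_j$ be the least power of $3$ that is at
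least $\max(3,W_{j-1}/\eta)$. Apply the claim with $k=k_j$ and $H=H_{j-1}$.
Replace $z$ by $z^*$, add $\gamma$ to $Y$, and let $H_j$ consist of the columns
in $H_{j-1}$ that $\gamma$ does not guard. Since weights never increase, a
member of $Y$ continues to guard whatever it guarded before.

In each round $\sum_Cb_C/k\leq\eta$, and in the first round this sum is zero.
By (a), for any set $A$ of columns, $\sum_{C\in A}v_C$ is at most
$$\epsilon|A|\;,\qquad2\epsilon|A|+\eta\;,\qquad4\epsilon|A|+3\eta$$
in the three rounds respectively. The hypothesis $\epsilon^3n\leq10^{-7}$
gives $72\epsilon\leq1/2$. Taking $|A|=1$ shows that $v_C\leq1/2$, as the
claim requires. By (c),
$$|H_j|\leq72\epsilon|H_{j-1}|+54\eta\;,$$
and hence
$$|H_3|\leq72^3\epsilon^3n+54\eta\left(1+\tfrac12+\tfrac14\right)<1\;.$$
So each column is guarded by one of the three cycles in the final family $Y$.

Let $W_3$ be the total weight of that family. We have
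$k_j\leq3+600W_{j-1}$, so (b) gives
$$1+W_j\leq c(1+\epsilon n)(1+W_{j-1})\;.$$
Since $W_0=0$, it follows that $W_3\leq c(1+\epsilon n)^3$. Now discard $z$
and apply Lemma \ref{tidying} to $Y$ alone. Every fold of the resulting torus
meets one of the three cycles, so there are at most $W_3$ folds. This proves
Proposition \ref{fewfolds}. \qed

\subsection{Bounding $t(K)$}

Sheets that do not turn are parallel, and the space between parallel sheets
contributes almost nothing. This principle goes back to Kneser and Haken. The
bundle we use is a version of the parallelity bundle in \cite{La}.

Let $\kappa$ be the sum of $s(R)$ over the regions $R\subset X$ with
$s(R)\geq3$. For these regions $s(R)\leq3(s(R)-2)$, so Lemma
\ref{oscillation} gives $\kappa\leq3F$.

Thicken the posts and walls. This gives $X^\circ$ a handle structure with a
$2$-handle for each segment in $X$, a $1$-handle for each region in $X$, and a
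$0$-handle for each of the balls in which $X$ meets the columns. On the
boundary of a $0$-handle, the $1$-handles are attached along disks and the
$2$-handles along bands. The union of these disks and bands is the complement
of disjoint disks in a sphere, so it is connected.

Call a handle \emph{parallel} if it is a $2$-handle, a $1$-handle with
$s(R)=2$, or a $0$-handle all of whose adjacent regions have $s(R)=2$. In the
last case the disks and bands form an annulus. So every parallel handle is a
product of a disk with an interval, with the ends of the interval on
$\partial X^\circ$, and these product structures extend the fibers given by
the segments. The parallel handles thus fit together to form an interval
bundle $P$ over a compact surface $\Sigma$. Let $G$ be the union of the other
handles.

On a $0$-handle of $G$, merge each maximal chain of bands and disks with
$s(R)=2$ into a single band. Each merged band has both ends on disks with
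$s(R)\geq3$. Every region with $s(R)\geq3$ supplies two such disks, so there
are $\kappa$ merged bands in all. The handles of $G$ are now polyhedra with at
most $c\kappa$ edges in total. The intersection $G\cap P$ is the part of $P$
over $\partial\Sigma$. It consists of the $\kappa$ merged bands and the
$\kappa$ rectangles in which $1$-handles of $G$ meet $2$-handles. Each of
these is a union of fibers, so they divide $\partial\Sigma$ into $2\kappa$
arcs.

The surface $\Sigma$ has no closed component. Otherwise the connected manifold
$X^\circ$ would be an interval bundle. As its boundary contains exactly one
torus, the base would be a Klein bottle, which does not embed in $S^3$. So
$\Sigma$ has at most $2\kappa$ components.

The endpoints of the fibers form a double cover of $\Sigma$. This cover has at
most $4\kappa$ boundary circles. It lies in $\partial X^\circ$, which consists
of a torus and at most two spheres, so each of its components has genus at
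most one. Hence $\chi(\Sigma)\geq-2\kappa$. We can therefore cut $\Sigma$ into
disks along at most $4\kappa$ arcs, and the bundles over these disks are
prisms.

We have now divided $X^\circ$ into polyhedra with at most $c\kappa$ edges in
total. Barycentric subdivision gives a triangulation with at most $c\kappa$
tetrahedra. Coning off any boundary spheres gives a triangulation of $X$. This
proves Proposition \ref{fewtets}. \qed

\section{Magnetic energy}\label{energy}

The Hardy--Littlewood--Sobolev inequality \cite[Theorem 4.3]{LL}, followed by
H\"older's inequality, gives
$$\Phi^2I(B)\leq c\left(\int_V|B|^{3/2}\right)^{4/3}
\leq c\,\operatorname{vol}(V)^{1/3}\int_V|B|^2\;,$$
as in \cite{FH}. Combining this with Theorem \ref{main}, we obtain the answer
to the question with which we began.

\begin{cor}
Every flux tube of type $K$ satisfies
$$t(K)\leq c\left(1+\frac{\operatorname{vol}(V)^{1/3}}{\Phi^2}
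\int_V|B|^2\right)^6.$$
In particular, for fixed volume and flux, only finitely many knot types have
ground state energy below any given level.
\end{cor}

The bound is independent of the twisting of the field inside the tube, so it
applies at once to all the framings in Moffatt's spectrum. The same finiteness
holds for the scale-invariant energy $|\Phi|^{-3/2}\int|B|^{3/2}$.

\section{How sharp is the bound?}

The exponent $6$ in the bound by $\ac(K)$ cannot be replaced by a number less
than $1$. The connected sum of $n$ trefoils has $\ac(K)\leq3n$, while its group
needs more than $n$ generators, so that $t(K)\geq n/c$. We conjecture that
$1$ is the right exponent in both parts of Theorem \ref{main}.

Our loss has a definite source. With $\epsilon$ a small constant, one peeling
gives a cycle whose total weight is proportional to $1+M$ and which guards all
but a small fraction of the columns. If it guarded all of them, the bound
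would be linear. The finer grid and the two further peelings are needed only
for the exceptional columns.

Two other questions remain. Corollary \ref{finite} bounds $\cro(K)$ by some
function of $\ac(K)$, but we have not shown that a polynomial will do, since
counting folds does not limit the braiding of sheets inside a column. Also,
Freedman and He define a second asymptotic crossing number, no larger than
$\ac(K)$, which counts only the crossings of one satellite over another. Lemma
\ref{packing} uses self-crossings as well, so our proof does not give
finiteness for that invariant.

\begin{thebibliography}{99}

\bibitem{BiS} {\sc M.~Sh. Birman and M.~Z. Solomyak},
{\em Piecewise-polynomial approximations of functions of the classes
$W_p^\alpha$}, Mat. Sb., 73 (1967), pp.~331--355.

\bibitem{BS} {\sc G.~Buck and J.~Simon},
{\em Total curvature and packing of knots}, Topology Appl., 154 (2007),
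pp.~192--204.

\bibitem{FH} {\sc M.~H. Freedman and Z.-X. He},
{\em Divergence-free fields: energy and asymptotic crossing number},
Ann. of Math. (2), 134 (1991), pp.~189--229.

\bibitem{FHW} {\sc M.~H. Freedman, Z.-X. He, and Z.~Wang},
{\em M\"obius energy of knots and unknots}, Ann. of Math. (2), 139 (1994),
pp.~1--50.

\bibitem{Gh} {\sc \'E.~Ghys}, {\em Groups acting on the circle},
Enseign. Math., 47 (2001), pp.~329--407.

\bibitem{GL} {\sc C.~McA. Gordon and J.~Luecke},
{\em Knots are determined by their complements}, J. Amer. Math. Soc., 2
(1989), pp.~371--415.

\bibitem{He} {\sc Z.-X. He},
{\em On the crossing number of high degree satellites of hyperbolic knots},
Math. Res. Lett., 5 (1998), pp.~235--245.

\bibitem{Ito} {\sc T.~Ito},
{\em A quantitative Birman--Menasco finiteness theorem and its application to
crossing number}, arXiv:2010.12150.

\bibitem{Ke} {\sc S.~Ketchell},
{\em The crossing number and arc index of satellite knots}, arXiv:2609.20900.

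\bibitem{Ki} {\sc R.~Kirby}, {\em Problems in low-dimensional topology}, in
Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., 1997, pp.~35--473.

\bibitem{La} {\sc M.~Lackenby}, {\em The crossing number of satellite knots},
Algebr. Geom. Topol., 14 (2014), pp.~2379--2409.

\bibitem{LL} {\sc E.~H. Lieb and M.~Loss}, {\em Analysis}, 2nd ed.,
Amer. Math. Soc., 2001.

\bibitem{MR} {\sc F.~Maggioni and R.~L. Ricca},
{\em On the groundstate energy of tight knots}, Proc. R. Soc. A, 465 (2009),
pp.~2761--2783.

\bibitem{MTTV} {\sc G.~L. Miller, S.-H. Teng, W.~Thurston, and S.~A. Vavasis},
{\em Separators for sphere-packings and nearest neighbor graphs}, J. ACM, 44
(1997), pp.~1--29.

\bibitem{Mo} {\sc H.~K. Moffatt}, {\em The energy spectrum of knots and links},
Nature, 347 (1990), pp.~367--369.

\bibitem{Pa} {\sc J.~Pardon},
{\em On the distortion of knots on embedded surfaces}, Ann. of Math. (2), 174
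(2011), pp.~637--646.

\bibitem{Ste} {\sc K.~Stephenson}, {\em Introduction to Circle Packing},
Cambridge Univ. Press, 2005.

\bibitem{St} {\sc A.~Stoimenow},
{\em On the satellite crossing number conjecture}, J. Topol. Anal., 3 (2011),
pp.~109--143.

\end{thebibliography}

\end{document}
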